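# Renormalized Feynman amplitudes on asymptotically hyperbolic manifolds and the conformal field theory at infinity.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, to all orders of perturbation theory and in every dimension, the conformal field theory that an interacting scalar field induces at the boundary of a negatively curved space. The interaction is any even local Lagrangian, and ultraviolet divergences are removed by the analytic renormalization of Speer and Dang–Zhang. On an arbitrary asymptotically hyperbolic manifold, we prove that the renormalized amplitudes converge in infinite volume. Their logarithmic singularities at infinity sum to a power whose exponent does not depend on the manifold, and this yields Weyl covariant boundary correlation functions.

On hyperbolic space we construct the state space and the dilation operator of the boundary theory. We prove that it is unitary, that it has discrete spectrum, and that its operator product expansion converges at each order whenever a sphere separates the points. The same expansion converges on convex cocompact hyperbolic manifolds.

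**Contents.** 1. Introduction. 2. Main results. 3. Preliminaries. 4. Infrared power counting. 5. Boundary values of Schwinger functions. 6. The operator product expansion. 7. Appendix: technical details.

## 1. Introduction.

**Analytic renormalization.** A Feynman amplitude is a product of Green functions, one for each edge of a graph. It is singular on the diagonals, and renormalization extends it across them. Speer [Sp] did this on flat space by attaching a complex exponent to each edge and removing the polar part of the resulting meromorphic function. Dang and Zhang [DZ] carried out this program on closed Riemannian manifolds. One problem they leave open is the case of noncompact manifolds with an asymptotic structure of the kind met in scattering theory. There the vertices must be integrated over an infinite volume, and the main object of interest is the behavior of the result at infinity.

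**Scattering theory at infinity.** Let $X$ be asymptotically hyperbolic of dimension $n+1$, with boundary defining function $x$. For $\Delta>n/2$, the Green function $G$ of $\nabla^*\nabla+\Delta(\Delta-n)$ vanishes like $x^\Delta$ in each variable [MM]. Its leading coefficient is, up to a constant, the kernel of the scattering operator, which is a conformally covariant object on $\partial X$ [JS, GZ]. This describes the free field at infinity. We want the corresponding theory for interacting fields.

**Holography in quantum field theory.** The AdS/CFT correspondence [Ma, GKP, Wi, BDHM] predicts the answer. The correlation functions of an interacting field should vanish like $x^{\Delta_\lambda}$, where $\Delta_\lambda$ depends on the coupling $\lambda$. Their leading coefficients should be the correlation functions of a conformal field theory. In particular, every local Lagrangian on hyperbolic space should give a unitary solution of the conformal bootstrap equations, order by order in $\lambda$ [HPPS, AABP].

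The difficulties are already visible for the interaction $\lambda\phi^4$. At second order, the two-point function contains
$$\int_{X\times X}G(z_1,w_1)\,G(w_1,w_2)^3\,G(w_2,z_2)\,dv(w_1)\,dv(w_2).$$
The cube must be renormalized uniformly as $w_1,w_2$ escape to infinity. The integral must converge although the volume grows exponentially. The result behaves like $x(z_1)^\Delta\log x(z_1)$, so this graph has no boundary value by itself. Only a sum of graphs can have one. Finally, the usual proof that an operator product expansion converges uses Hilbert space inequalities [PRER]. These give no bound on the coefficients of a formal series in $\lambda$.

This paper proves the prediction at every loop order and for any number of points, for a scalar field with an even interaction.

## 2. Main results.

### 2.1. Feynman amplitudes.

Let $\overline X$ be a compact connected manifold of dimension $n+1\ge2$, with nonempty boundary and interior $X$. Let $x$ be a boundary defining function. We assume that $g$ is *asymptotically hyperbolic*: $\bar g=x^2g$ is a smooth metric on $\overline X$, and $|dx|_{\bar g}=1$ on $\partial X$. We write $d$ and $dv$ for the distance and the volume of $g$. Fix $\Delta>n/2$ and put
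$$P=\nabla^*\nabla+\Delta(\Delta-n).$$
We assume that $P$ has no $L^2$ kernel. This excludes finitely many values of $\Delta$, and none on hyperbolic space. Let $G$ be the kernel of $P^{-1}$.

**Definition 2.1 (Feynman rules).** An *interaction* is a formal series $\mathcal L=\sum_{j\ge1}\lambda^j\mathcal L_j$. Each $\mathcal L_j$ is a finite real linear combination of complete metric contractions of covariant derivatives of $\phi$ and of the curvature. Each monomial has positive even degree in $\phi$.

A *Feynman graph* $\Gamma$ has external vertices with one half-edge each, and labelled internal vertices. An internal vertex carries a monomial of $\mathcal L$ and has one half-edge for each factor $\phi$. The half-edges are paired into edges, and self-loops are allowed.

For a kernel $Q$ and an edge $e$, let $Q_e$ be $Q$ evaluated at the ends of $e$ and differentiated as its half-edges prescribe. The amplitude of $\Gamma$ is the formal product $t_\Gamma=\prod_eG_e$. The coefficients and contractions at the vertices are understood. We also allow unpaired half-edges, in which case the amplitude is tensor valued.

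Let $a_j$ be the heat coefficients of $P$. Let $\chi$ be a cutoff with small support, equal to $1$ near $0$. For large $N$, put
$$Q^s=\frac{\chi(d)}{\Gamma(s)}\int_0^1\frac{e^{-d^2/4t}}{(4\pi t)^{(n+1)/2}}\sum_{j\le N}a_j\,t^{j+s-1}\,dt,\qquad \Theta=G-Q^1 .$$
Let $\mathrm{Ev}$ be the evaluator of [GPZ] and [DZ, §6]. It projects a meromorphic germ with linear poles at $s=(1,\dots,1)$ onto its holomorphic part, and then evaluates at that point.

**Definition 2.2 (Renormalized amplitudes).**
$$\boxed{\mathcal R(t_\Gamma)=\sum_{F\subset E(\Gamma)}\mathrm{Ev}\Big(\prod_{e\in F}Q_e^{s_e}\Big)\prod_{e\notin F}\Theta_e .}$$

The appendix shows that this distribution is well defined and independent of $\chi$ and $N$. On a closed manifold the same formula gives the renormalization map of [DZ].

### 2.2. Boundary correlation functions.

The *Schwinger functions* are the formal series
$$S(z_1,\dots,z_m)=\lim_{\varepsilon\to0}\sum_{k\ge0}\frac{(-1)^k}{k!}\sum_\Gamma\int_{X^k}\mathcal R(t_\Gamma)\prod_{v\text{ internal}}(1-\chi)\big(x(z_v)/\varepsilon\big)\,dv(z_v).\tag{2.1}$$
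Here $\Gamma$ has $m$ external and $k$ internal vertices, and each of its components contains an external vertex. Limits, estimates and regularity statements for formal series are always meant coefficient by coefficient.

> **Theorem 2.1.** (i) The limit (2.1) exists graph by graph and is smooth off the diagonals.
>
> (ii) There is a series $\Delta_\lambda\in\Delta+\lambda\mathbb R[[\lambda]]$, depending only on $n$, $\Delta$ and $\mathcal L$, such that for every $m$
> $$W(z_1,\dots,z_m)=\prod_{i=1}^mx(z_i)^{-\Delta_\lambda}\,S(z_1,\dots,z_m)$$
> extends to a locally Hölder continuous function of $m$ distinct points of $\overline X$.

The values of $W$ on $\partial X$ are the boundary correlation functions. Replacing $x$ by $e^\omega x$ multiplies the boundary metric by $e^{2\omega}$ and $W$ by $\prod_ie^{-\Delta_\lambda\omega(z_i)}$. So they are Weyl covariant of weight $\Delta_\lambda$.

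### 2.3. The conformal field theory.

Let $\mathbb H=\{z=(x,y):x>0,\ y\in\mathbb R^n\}$, with the metric $x^{-2}(dx^2+|dy|^2)$. On $\mathbb H$ we define $W$ using the coordinate $x$. Put
$$\iota(z)=z/|z|^2,\qquad \mathbb B=\{z:\ x\ge0,\ 0<|z|\le1\}.$$
A *configuration* is a finite set of points, each in the interior or on the boundary.

Let $\mathfrak F$ be the symmetric Fock space with creation operators $a_\alpha^*$, $\alpha\in\mathbb N^n$. Put $E_\alpha=\Delta+|\alpha|$ and $H=\sum E_\alpha a_\alpha^*a_\alpha$. The eigenspace $\mathfrak F_E$ of $H$ is finite dimensional. It is the space of local operators $\partial^{\alpha_1}\mathcal O\cdots\partial^{\alpha_k}\mathcal O$ of dimension $E$ in the free boundary theory. Put $\mathcal V_E=\mathfrak F_E[[\lambda]]$, with the inner product of $\mathfrak F$ and with $\lambda$ real.

> **Theorem 2.2.** Let $X=\mathbb H$. For each eigenvalue $E$ of $H$, there are a self-adjoint operator $D=E+O(\lambda)$ on $\mathcal V_E$ and vectors $\Psi_E(Y)\in\mathcal V_E$, indexed by configurations $Y\subset\mathbb B$, with the following properties.
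>
> (i) For all $Y,Y'\subset\mathbb B$ and all $0<q<1$,
> $$q^{|Y|\Delta_\lambda}\prod_{z\in Y'}|z|^{-2\Delta_\lambda}\;W(\iota Y'\cup qY)=\sum_E\big\langle\Psi_E(Y'),\,q^D\,\Psi_E(Y)\big\rangle.\tag{2.2}$$
> The series converges absolutely at every order in $\lambda$.
>
> (ii) The vectors $\Psi_E(Y)$ span $\mathcal V_E$. Moving the points of $Y$ along Killing fields $\xi$ defines a representation $\pi$ of the conformal Lie algebra on $\bigoplus_E\mathcal V_E$, in which $D$ generates the dilations. It is unitary in the sense of radial quantization: $\pi(\xi)^*=-\pi(\iota_*\xi)$.

Formula (2.2) is the operator product expansion in radial quantization. It shows in particular that $W$ is reflection positive over the ordered ring $\mathbb R[[\lambda]]$. The eigenvalues of $D$ are the dimensions of the composite operators. No nonresonance condition on $\Delta$ is needed.

Since $W$ is symmetric and Möbius covariant, (2.2) applies to any sphere that splits the points into two groups. The series obtained from different spheres have the same sum. These equalities are the crossing equations.

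The last theorem says that the expansion is local: the same $D$ and $\Psi_E$ work on other manifolds.

> **Theorem 2.3.** Suppose that $\overline X$ has a boundary chart $\{x\ge0,\ |z|<R_0\}$, with $R_0>1$, in which $g$ is the metric of $\mathbb H$ and $x$ is the defining function. For every configuration $Y'$ outside $\{|z|<1\}$, there are linear forms $\Lambda_E(Y')$ on $\mathcal V_E$ such that
> $$q^{|Y|\Delta_\lambda}\,W(Y'\cup qY)=\sum_E\Lambda_E(Y')\big(q^D\,\Psi_E(Y)\big)$$
> for all $Y\subset\mathbb B$ and $0<q<1$. The series converges absolutely at every order in $\lambda$.

Such charts exist at every boundary point of a convex cocompact hyperbolic manifold. Examples are thermal AdS and the Euclidean BTZ black hole.

**Related works.** Bertola, Bros, Moschella and Schaeffer [Be] obtain conformal fields from AdS fields under the assumption that boundary limits exist. Dütsch and Rehren [DR] proposed to renormalize in the bulk and then pass to the boundary, and tested this at low order. Harlow and Stanford [HS] discuss such limits by path integral arguments.

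The closest work to Theorem 2.1 is that of Bañados, Bianchi, Muñoz and Skenderis [BBMS]; see also [Lo]. For $\phi^4$ on hyperbolic space, they renormalize the two-point function at two loops and the four-point function at one loop. They name general correlators at all loops as a further problem. Kopper and Müller [KM] renormalize massive $\phi^4$ on a class of four-manifolds that may be noncompact. Hollands [Ho] proves decay at all orders on de Sitter space.

The structure in Theorem 2.2 is the one expected in [HPPS, FKPS, Pa]. Loop computations and recursive methods supporting it are given in [AABP, BSS, Yu, Fr]. Hollands and Kopper [HK] prove convergence of the operator product expansion at each loop order for massive $\phi^4$ on flat $\mathbb R^4$, by a different method. We know of no earlier proof of Theorem 2.1(ii) or of Theorem 2.2 at all orders.

The ultraviolet argument in the appendix is that of [Sp, DZ], with parameters added. The shortening of Euler circuits in Section 4 is borrowed from the travelling salesman problem [Ch]. The decomposition in Section 6 adapts the renewal method of Ornstein–Zernike theory [CIV].

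**Perspectives.** Our results concern formal series, and nothing is claimed about summation in $\lambda$. The metric is fixed, so graviton loops are not treated. Odd interactions are also excluded, since a subgraph attached by one edge can diverge at infinity. Where the metric is not exactly hyperbolic, we do not construct an operator product expansion.

## 3. Preliminaries.

This section collects the estimates which reduce renormalized amplitudes to integrals of positive functions. Norms and covariant derivatives refer to $g$.

### 3.1. Weights.

Let $\bar d$ be the distance of $\bar g$, and put
$$r(z,w)=x(z)+x(w)+\bar d(z,w),\qquad\sigma(z,w)=\frac{x(z)x(w)}{r(z,w)^2}\le\frac14 .$$
The function $r$ satisfies the triangle inequality. Hence
$$\sigma(z,w)\sigma(w,z')\le4\sigma(z,z'),\qquad c\,x(z)x(w)\le\sigma(z,w)\le\frac{x(z)}{r(z,w)}.\tag{3.1}$$
The weights $x,r,\sigma$ are *slowly varying*: they change by a bounded factor when a point moves a bounded $g$-distance. On $\mathbb H$ we have $\sigma\asymp e^{-d}$, and $\sigma$ may equally be computed in the half-space model.

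The manifold $X$ has bounded geometry. Near the boundary we use the *rescaled charts* $(u,v)\mapsto(x_0u,\ y_0+x_0v)$. In these charts, the metric depends smoothly on the center $(x_0,y_0)$ up to $x_0=0$.

Since $dv=x^{-n-1}dv_{\bar g}$, we have for $p\in\overline X$ and $c>n$
$$\int_{r(p,w)\le R}x(w)^c\,dv(w)\le CR^c.\tag{3.2}$$

**Lemma 3.1.** If $n/2<a<b$, then
$$\int\sigma(z,w)^bx(w)^a\,dv(w)\le Cx(z)^a,\qquad\int\sigma(z,w)^b\sigma(w,z')^b\,dv(w)\le C\sigma(z,z')^a .$$

*Proof.* By (3.2), the dyadic shell $r(z,w)\asymp R\ge x(z)$ contributes $O(x(z)^bR^{a-b})$ to the first integral. Summing gives the first bound.

For the second, by symmetry we may integrate over $r(w,z')\ge r(z,w)$. There $r(w,z')\ge r(z,z')/2$, so
$$\sigma(w,z')^b\le\sigma(w,z')^a\le C\sigma(z,z')^a\big(x(w)/x(z)\big)^a .$$
Now apply the first bound. ∎

### 3.2. The Green function.

Blow up the diagonal of $\partial X\times\partial X$ in $\overline X\times\overline X$. Let $R$ be a defining function of the front face. Locally $R=(x^2+x'^2+|y-y'|^2)^{1/2}$.

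**Theorem 3.2** (Mazzeo–Melrose [MM, Theorem 7.1]; see also [JS] and [Gu, §3.3]). We have $G=G_0+G_1+G_2$, where:

- $G_0$ is conormal of order $-2$ to the lifted diagonal, smoothly up to the front face, and vanishes to infinite order at the other faces;
- $G_1$ is $(xx'/R^2)^\Delta$ times a smooth function on the blow-up;
- $G_2\in(xx')^\Delta C^\infty(\overline X\times\overline X)$.

The restriction of $G$ to each fiber of the front face is the Green function $G^{\mathbb H}$ of $\mathbb H$.

We use three consequences. First, $G(z,\cdot)$ is integrable near $z$, uniformly in $z$, and
$$|\nabla^jG(z,w)|\le C\sigma(z,w)^\Delta\qquad\text{for }d(z,w)\ge c.\tag{3.3}$$

Second, for $y\in\partial X$ put $K(y,w)=\lim_{z\to y}x(z)^{-\Delta}G(z,w)$. By the mean value theorem, for a large constant $C_0$,
$$|K(y,w)|\le\frac{Cx(w)^\Delta}{r(y,w)^{2\Delta}},\qquad\Big|\frac{G(z,w)}{x(z)^\Delta}-K(y,w)\Big|\le C\,\frac{r(y,z)}{r(y,w)}\,\frac{x(w)^\Delta}{r(y,w)^{2\Delta}}\quad\text{if }r(y,w)\ge C_0\,r(y,z).\tag{3.4}$$

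Third, at any boundary point we can choose *adapted coordinates* $(x,y)$, centered there, with $\bar g=dx^2+|dy|^2$ at the center. They identify $U_\varepsilon=\{x^2+|y|^2<\varepsilon^2\}$ with a subset of $\mathbb H$. Since $2\Delta>1$, we have, uniformly in the center,
$$|\nabla^j(G-G^{\mathbb H})|\le C\varepsilon\,\sigma^\Delta\qquad\text{on }U_\varepsilon\times U_\varepsilon,\text{ for }d\ge c.\tag{3.5}$$

### 3.3. Uniform bounds for renormalized amplitudes.

Split the vertices of a graph into a set $I$ of *integrated* vertices and a set $J$ of *pinned* vertices. For a smooth function $\varphi$ of all positions, put
$$A_\Gamma(\varphi)(z_J)=\int_{X^I}\mathcal R(t_\Gamma)\,\varphi\,dv_I .$$
Let $[\varphi]_j(z)$ be the supremum of the derivatives of $\varphi$ of order at most $j$, over the product of the unit balls around the points $z_v$. Write $\sigma_e$ for $\sigma$ evaluated at the ends of $e$. The following proposition is proved in the appendix.

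**Proposition 3.3.** Let $\varphi$ have compact support in the integrated variables.

(a) The distribution $\mathcal R(t_\Gamma)$ is real, is invariant under isometries and relabelling, and is multiplicative on disjoint unions. On an open set where the ends of $e$ are distinct, the smooth factor $G_e$ can be taken out of $\mathcal R$.

(b) The function $A_\Gamma(\varphi)$ is smooth where the pinned points are distinct. There is $\nu=\nu(\Gamma)$ such that, when their mutual distances are at least $c>0$,
$$\boxed{|\nabla^jA_\Gamma(\varphi)|\le C\int_{X^I}[\varphi]_{j+\nu}\prod_e\sigma_e^\Delta\,dv_I .}\tag{3.6}$$

(c) If $\varphi$ is supported where all vertices lie in $U_\varepsilon$, then the difference of the amplitudes on $X$ and on $\mathbb H$ satisfies (3.6) with an extra factor $\varepsilon$.

(d) Let $\Gamma$ be the union of two graphs $\Gamma_1,\Gamma_2$ that share only a vertex $w$. Pairing $\mathcal R(t_\Gamma)$ with a test function $\varphi_2$ of the other vertices of $\Gamma_2$ gives $\mathcal R(t_{\Gamma_1})\,A_{\Gamma_2}(\varphi_2)(z_w)$. For a single edge between two vertices, $\mathcal R(G_e)=G_e$.

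When the right side of (3.6) is finite, we define $A_\Gamma(\varphi)$ without the support condition by using cutoffs. These should have uniformly bounded derivatives and be eventually equal to $1$ on every compact set, as in (2.1). By dominated convergence, the limit exists, is independent of the cutoffs, and retains the properties above.

By slow variation, an inequality between weights that holds on the support of $\varphi$ also holds on the support of $[\varphi]_j$, up to a constant.

## 4. Infrared power counting.

We now estimate the right side of (3.6) and define $\Delta_\lambda$. Throughout, $\kappa=(\Delta-n/2)/4$.

### 4.1. Two lemmas on graphs.

**Lemma 4.1.** Suppose that every integrated vertex has even degree and that every component meets $J$. Then the edges can be partitioned into trails $\gamma$ whose ends $\gamma_\pm$ lie in $J$ and whose other vertices lie in $I$. For $n/2<a<b$,
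$$\int_{X^I}\prod_e\sigma_e^b\,dv_I\le C\prod_\gamma\sigma(z_{\gamma_-},z_{\gamma_+})^a .$$

*Proof.* Identify all vertices of $J$. The resulting graph is connected and all its degrees are even, so it has an Euler circuit. Cut the circuit at its visits to $J$. This gives the trails.

Mark one visit to each integrated vertex, and remove the unmarked visits using (3.1). The product is then bounded by a product of chains in which each integration variable occurs once. Apply Lemma 3.1 repeatedly, with exponents decreasing from $b$ to $a$. ∎

A pinned vertex of odd degree is joined by a trail to a different pinned vertex. For the graphs in (2.1), the trails pair the external vertices. Together with (3.6), this proves **Theorem 2.1(i)**. It also gives, for every $a<\Delta$ and for points at mutual distance at least $c$,
$$|\nabla^jS(z_1,\dots,z_m)|\le C\sum_{\text{pairings}}\ \prod_{\text{pairs }\{i,i'\}}\sigma(z_i,z_{i'})^a .\tag{4.1}$$

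**Lemma 4.2.** Suppose that $r(z_i,z_j)\ge c$ for distinct $i,j\in J$. Let $c_j$ be the least number of edges leaving a vertex set that contains $j$ and no other pinned vertex. Then
$$\prod_e\sigma_e\le C\prod_{j\in J}x(z_j)^{c_j}.$$

*Proof.* For $t>0$, consider the vertices with $x(z_v)\le t$. Link two of them when $r(z_v,z_w)\le t$, and call the connected classes clusters. Let $N(t)$ be the sum, over clusters, of the number of edges of the graph leaving the cluster.

An edge $vw$ can leave the cluster of $v$ only when $x(z_v)\le t<r(z_v,z_w)$. Therefore
$$\int_0^\infty N(t)\,\frac{dt}t\le-\sum_e\log\sigma_e .$$
For $t<c/|V(\Gamma)|$, no cluster contains two pinned vertices. So $N(t)\ge\sum_jc_j1_{x(z_j)\le t}$ in this range. Integration gives the claim. ∎

### 4.2. The self-energy and the anomalous dimension.

A *self-energy graph* is a connected graph of internal vertices, without bridges, with two unpaired half-edges. They sit at vertices $v$ and $w$, which may coincide. Such a graph acts on a function $u$ as follows. Attach $u$ at $w$, integrate over all vertices except $v$, and apply the adjoint of the derivative carried by the unpaired half-edge at $v$.

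Let $-\Sigma=-\sum_{k\ge1}\lambda^k\Sigma_k$ be the sum of these operators, with the weights of (2.1).

**Lemma 4.3.** For all $j$ and $k$ there is $j'$ such that
$$|\nabla^j\Sigma_ku(z)|\le C\int\sigma(z,w)^{\Delta+\kappa}\,[u]_{j'}(w)\,dv(w).\tag{4.2}$$
Put $\delta=\min(1/4,\kappa/8)$. There are holomorphic functions $\widehat\Sigma_k$ on $|\zeta-\Delta|<\kappa/2$, real on the real axis and independent of $X$, such that
$$\big|\nabla^j\big(\Sigma_kx^\zeta-\widehat\Sigma_k(\zeta)x^\zeta\big)\big|\le Cx^{\operatorname{Re}\zeta+2\delta}.\tag{4.3}$$

*Proof.* Suppose $v\ne w$. An edge cut separating $v$ from $w$ has odd size, and there are no bridges. So every such cut has at least three edges. By Menger's theorem, there are three edge-disjoint paths from $v$ to $w$. Hence $\prod\sigma_e\le C\sigma(z_v,z_w)^3$, by (3.1). Connectedness also gives $\prod\sigma_e\le C\sigma(z_v,z_p)$ for every vertex $p$.

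Split the exponent as $\Delta=\kappa+\kappa/2+(\Delta-3\kappa/2)$. Use the two inequalities on the first two parts. Use Lemma 4.1, with $a=\Delta-2\kappa$, on the third. This gives
$$\int\max_p\sigma(z_v,z_p)^{-\kappa/2}\prod_e\sigma_e^\Delta\prod_{p\ne v,w}dv(z_p)\le C\sigma(z_v,z_w)^{\Delta+\kappa}.\tag{4.4}$$
If $v=w$, Lemma 4.1 bounds the same integral by a constant. In both cases (4.2) follows from (3.6).

On $\mathbb H$, the integral defining $\Sigma_kx^\zeta$ converges by (4.2) and the proof of Lemma 3.1. By invariance under translations and dilations, it is a multiple of $x^\zeta$. This defines $\widehat\Sigma_k(\zeta)$.

On $X$, it suffices to consider $z$ near the boundary. Take adapted coordinates at a nearest boundary point, and put $\varepsilon=x(z)^{1/2}$. At every vertex insert a cutoff with bounded derivatives, supported in $U_\varepsilon$ and equal to $1$ on $U_{\varepsilon/2}$. By Proposition 3.3(c), the cut-off amplitudes on $X$ and $\mathbb H$ differ by $O(\varepsilon x^{\operatorname{Re}\zeta})$.

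In the complementary terms, some vertex satisfies $\sigma(z,z_p)\le Cx(z)/\varepsilon=C\varepsilon$. By (4.4), these terms are $O(\varepsilon^{\kappa/2}x^{\operatorname{Re}\zeta})$ on both spaces. The same bounds hold for derivatives, which proves (4.3). ∎

Since $2\Delta\ne n$, there is a unique $\Delta_\lambda\in\Delta+\lambda\mathbb R[[\lambda]]$ with
$$\boxed{\Delta_\lambda(\Delta_\lambda-n)=\Delta(\Delta-n)+\sum_{k\ge1}\lambda^k\,\widehat\Sigma_k(\Delta_\lambda).}$$
We also have $Px^\zeta=\big(\Delta(\Delta-n)-\zeta(\zeta-n)\big)x^\zeta+O(x^{\operatorname{Re}\zeta+1})$. Apply Cauchy's estimates on the circle $|\zeta-\Delta|=\delta$ to this formula and to (4.3). We obtain, with all covariant derivatives,
$$(P+\Sigma)\,x^{\Delta_\lambda}=O(x^{\Delta+\delta}).\tag{4.5}$$

## 5. Boundary values of Schwinger functions.

We prove Theorem 2.1(ii). It suffices to treat the sum $S^c$ of the connected graphs.

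Fix distinct points of $\overline X$, with neighborhoods $U_1,\dots,U_m$ whose closures are disjoint. At boundary points we take collar charts. For $z_i\in U_i$, write $x_i=x(z_i)$ and $F=\prod_ix_i^{-\Delta_\lambda}S^c$.

The notation $A\lesssim B$ means that
$$|A|\le C_\eta\,(x_1\cdots x_m)^{-\eta}B\qquad\text{for every }\eta>0 .$$
The bound (4.1) holds graph by graph, so $\nabla^jF\lesssim1$ for all $j$. We first show that a derivative in $z_i$ gains a fixed power of $x_i$. We then use this gain to remove the loss $\eta$.

### 5.1. A gain in one variable.

**Proposition 5.1.** For all $i$ and $j$, we have $\nabla^j\nabla_{z_i}F\lesssim x_i^{\delta/2}$.

*Proof.* Take $i=1$. We may assume that $U_1$ meets the boundary, and we fix $y\in U_1\cap\partial X$. We let $z=z_1$ range over all of $X$.

For $l\ge2$, let $f_l$ be supported in a ball of small fixed radius around $z_l$, with uniformly bounded derivatives. Put
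$$u(z)=\prod_{l\ge2}x_l^{-\Delta}\;S^c(z,f_2,\dots,f_m),\qquad M_0(z)=\sum_{l\ge2}\Big(\frac{\sigma(z,z_l)}{x_l}\Big)^\Delta,\qquad M(z)=r(y,z)^\delta M_0(z).$$
We have $M_0\ge cx^\Delta$ everywhere. For a small $c_0$, we have $M_0\asymp x^\Delta$ on $r(y,z)\le c_0$.

Let $\mathcal M$ be the class of functions $h$ with $\nabla^jh\lesssim M$ for all $j$, uniformly in $y$, $z_l$ and $f_l$. It contains every function that is $O(x^{\Delta+\delta})$ with all derivatives.

*Step 1: the Dyson equation.* We claim that
$$u=G(f-\Sigma u),\qquad f\in\mathcal M[[\lambda]].\tag{5.1}$$
Cut each graph at the edge of the external vertex $1$. Cut it also at the next bridge separating $1$ from all other external vertices, if there is one. By parity, the piece between the two cuts has no bridges, so it is a self-energy graph. Proposition 3.3(d) now gives the equation, where $f$ collects the graphs with no second cut.

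For $m=2$, we have $f=x_2^{-\Delta}f_2\in\mathcal M$. For $m\ge4$, the graphs in $f$ have a vertex of odd degree pinned at $z$. Apply Lemma 4.1 with this vertex and the remaining external vertices pinned. The point $z$ is $r$-close to at most one $z_l$, so we get $\nabla^jf\lesssim M_0$.

Every cut separating $z$ from the remaining external vertices has at least three edges. For $r(y,z)\le c_0$, Lemma 4.2 therefore gives $\prod\sigma_e\le Cx(z)^3\prod_{l\ge2}x_l$. Use this with exponent $\kappa$, and Lemma 4.1 with exponent $\Delta-\kappa$. We get $\nabla^jf\lesssim x^{\Delta+2\kappa}$ in that region. This proves (5.1).

*Step 2: $\Sigma_k\mathcal M\subset\mathcal M$.* By (3.1),
$$r(y,w)\le\frac{2r(y,z)}{\sigma(z,w)},\qquad \frac1{x(w)}\le\frac1{x(z)\,\sigma(z,w)} .$$
Insert these in (4.2). Since $\delta<\kappa$, Lemma 3.1 gives the claim.

*Step 3: if $h\in\mathcal M$, then $Gh-cx^\Delta\in\mathcal M$ for a constant $c\lesssim1$.* Take $c=\int K(y,w)h(w)\,dv(w)$.

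By (3.2) and (3.4), a shell $r(y,w)\asymp R'\le c_0$ contributes $O\big(R'^{\,\delta-\eta}\prod_{l\ge2}x_l^{-\eta}\big)$ to $\int|Kh|$. In the region $r(y,w)\ge c_0$, we have $|K|\le C\sigma(o,w)^\Delta$ for a fixed interior point $o$. So this region contributes $\lesssim1$, by Lemma 3.1. Thus $c\lesssim1$.

Put $R=r(y,z)$. If $R\ge c_0/C_0$, then (3.3) and Lemma 3.1 give $Gh-cx^\Delta\lesssim M_0\asymp M$. Otherwise, split
$$Gh(z)-cx(z)^\Delta=\int\big(G(z,w)-x(z)^\Delta K(y,w)\big)h(w)\,dv(w)$$
at $r(y,w)=C_0R$.

In the inner region, $h\lesssim R^\delta M_0$. The term with $G$ is $\lesssim R^\delta x^\Delta$ by Lemma 3.1, and so is the term with $K$ by the shell estimate. In the outer region, (3.4) bounds the integral by
$$x^\Delta\sum_{R'\ge R\text{ dyadic}}\frac R{R'}\,R'^{\,\delta-\eta}\prod_{l\ge2}x_l^{-\eta}\lesssim x^\Delta R^\delta,$$
up to a constant. Finally, $P(Gh-cx^\Delta)=h-cPx^\Delta$ belongs to $\mathcal M$. Interior elliptic estimates give the bounds on derivatives.

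*Step 4: exponentiation.* We claim that $u-c\,x^{\Delta_\lambda}\in\mathcal M[[\lambda]]$ for a formal series $c\lesssim1$ that is independent of $z$.

The coefficients of $x^{\Delta_\lambda}$ lie in $L^2$ with all their derivatives, so $GPx^{\Delta_\lambda}=x^{\Delta_\lambda}$. For any series $c$, the difference $h=u-cx^{\Delta_\lambda}$ therefore satisfies
$$h=G\big(f-c\,(P+\Sigma)x^{\Delta_\lambda}-\Sigma h\big).$$
Suppose that $c\lesssim1$ and that the coefficients of $h$ below order $k$ belong to $\mathcal M$. By (4.5) and Steps 1–3, the coefficient of order $k$ lies in $c'x^\Delta+\mathcal M$, with $c'\lesssim1$. Replace $c$ by $c+\lambda^kc'$. This proves the claim by induction.

*Step 5: removal of the test functions.* Step 4 gives $\nabla(x^{-\Delta_\lambda}u)\lesssim r(y,z)^\delta$ on $U_1$. Given $z$, choose $y$ with $r(y,z)\asymp x(z)$.

At each order, the resulting estimate is multilinear in the $f_l$ and uses finitely many of their derivatives. So, by Fourier expansion, $\nabla_{z_1}F\lesssim x_1^\delta$ in a Sobolev norm $H^{-p}$ on the product of the small balls. In every positive Sobolev norm, $\nabla_{z_1}F\lesssim1$. After a cutoff, use
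$$\|\cdot\|_{H^j}^2\le\|\cdot\|_{H^{-p}}\|\cdot\|_{H^{2j+p}}$$
and the Sobolev embedding. ∎

### 5.2. Proof of Theorem 2.1(ii).

Let $V_i$ be one of the vector fields $x\partial_x$, $x\partial_y$ in the variable $z_i$. In each collar variable $x_l$ with $l\ne i$, write $V_iF$ as its value at a fixed height, minus the integral of $x_l\partial_{x_l}V_iF$ against $dx_l/x_l$ up to that height.

This gives finitely many terms. Each is an integral over the variables $x_l$, $l\in A$, for some set $A$, while the other heights $x_l$, $l\ne i$, stay bounded below. The integrand contains a derivative in every variable of $A\cup\{i\}$. By Proposition 5.1, it is
$$\lesssim\min_{l\in A\cup\{i\}}x_l^{\delta/2},\qquad\text{and hence}\qquad O\Big(\prod_{l\in A\cup\{i\}}x_l^{\delta/3m}\Big).$$
The integrals converge down to $x_l=0$. Therefore $|V_iF|\le Cx_i^{\delta/3m}$, with no loss.

Thus the $\bar g$-gradient of $F$ in $z_i$ is $O(x_i^{\delta/3m-1})$. Join two points at $\bar g$-distance $t$ by moving inward by $t$, then across, then back. This shows that $F$ is Hölder continuous of exponent $\delta/3m$ up to the boundary. ∎

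## 6. The operator product expansion.

We work on $\mathbb H$ until §6.6. Put $\tau=\log|z|$ and $o=(1,0)$. All covariant derivatives of $\tau$ are bounded.

We regard $\tau$ as time. A graph has finitely many vertices, so between the two groups of external points there are time intervals containing no vertex. Across these the evolution is free, and we can insert the spectral decomposition of $H$. The intervals may be taken arbitrarily short, which will give convergence for all $q<1$.

### 6.1. Normal modes.

We use the classical formulas [BF, BL]
$$G^{\mathbb H}=C_\Delta\,\xi^{-\Delta}\,{}_2F_1\Big(\tfrac\Delta2,\tfrac{\Delta+1}2;\Delta-\tfrac n2+1;\xi^{-2}\Big),\qquad\xi=\cosh d,$$
$$G^{\mathbb H}(z,w)=\sum_{\alpha\in\mathbb N^n}f_\alpha(z)\,f_\alpha(\iota w)\qquad\text{for }|z|<|w|.\tag{6.1}$$
The $f_\alpha$ are real, linearly independent solutions of $Pf=0$, and $f_\alpha$ is homogeneous of degree $E_\alpha$.

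**Lemma 6.1.** For every $\varepsilon>0$,
$$|\nabla^jf_\alpha(z)|\le C_{j,\varepsilon}\,e^{\varepsilon E_\alpha}\,|z|^{E_\alpha-\Delta}x^\Delta.$$
In particular, for $\ell>0$ and $\tau(z)\le-2\ell$,
$$|\nabla^jf_\alpha(z)|\le Ce^{-\ell E_\alpha}\sigma(z,o)^\Delta.\tag{6.2}$$

*Proof.* Let $|z|=1$. For the pair $(qz,z)$ we have $\xi=1+(1-q)^2/(2qx^2)$. This lies in $[-1,1]$ only when $|q|=1$. Hence $(qx^2)^{-\Delta}G^{\mathbb H}(qz,z)$ is holomorphic in $|q|<1$, and jointly continuous in $q$ and $x\in[0,1]$.

Its Taylor coefficient of degree $p$ is $x^{-2\Delta}\sum_{|\alpha|=p}f_\alpha(z)^2$. Cauchy's estimate and homogeneity give the case $j=0$. Elliptic estimates on small balls give the derivatives. ∎

### 6.2. Cutting graphs into blocks.

Until §6.5, the configurations $Y,Y'\subset\mathbb B$ consist of interior points. We study
$$S(T)=S(\iota Y'\cup e^{-T}Y).$$
Fix $\ell>0$ and an even function $b\in C_c^\infty(-\ell,\ell)$ with $\int b=1$. At each internal vertex insert
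$$1=\int b(\tau(z_v)-t_v)\,dt_v,$$
and call $t_v$ the *time* of $v$. For fixed times, the amplitude is paired with a smooth function. We may therefore cut up the domain of the times by sharp inequalities.

A *gap* of a finite subset of $\mathbb R$ is an interval of length greater than $6\ell$ between consecutive elements.

Components without external vertices, called vacuum graphs, are absent from $S$. This condition cannot be checked locally in time, so we put some of them back. A connected vacuum graph with given times is *retained* if its times have a gap and their convex hull meets $[-T,0]$. Define $Z(T)$ like $S(T)$, but allowing retained vacuum components.

**Lemma 6.2.** We have $Z(T)=e^{e_0T+e_1}S(T)$, where $e_0,e_1\in\lambda\mathbb R[[\lambda]]$ do not depend on $T$, $Y$ or $Y'$.

*Proof.* Consider a connected vacuum graph whose times have a gap. After a dilation, the gap is centered at $0$. An edge crossing it joins $\tau(z)\le-2\ell$ to $\tau(w)\ge2\ell$, so $\sigma(z,w)\le C\sigma(z,o)\sigma(o,w)$. In (3.6), reroute these edges through a pinned vertex $o$.

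The new graph is connected. So its product of weights is at most $C\sigma(o,z_v)\le Ce^{-|t_v|}$ for each $v$. Use this with exponent $\kappa$, and Lemma 4.1 with exponent $\Delta-\kappa$. The amplitude is finite, and it decays exponentially in the diameter of the set of times.

The amplitude is invariant under a common translation of the times. The translations for which the convex hull meets $[-T,0]$ have measure $T+\operatorname{diam}\{t_v\}$. Hence the retained connected vacuum graphs sum to $e_0T+e_1$. The exponential formula for disjoint unions completes the proof. ∎

Put $T_k=6\ell(k+1)$.

**Proposition 6.3.** There are formal series of compactly supported measures $\psi_Y(dL)$ and $\mathcal B(dL)$ on $(0,\infty)$. The first takes values in $\mathfrak F$. The second takes values in self-adjoint operators, is independent of $Y$, and is $O(\lambda)$. Through order $\lambda^k$ and for $T>T_k$,
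$$Z(T)=\sum_{p\ge0}\int\big\langle\psi_{Y'}(dL'),\,e^{-g_pH}\mathcal B(dL_p)\cdots\mathcal B(dL_1)\,e^{-g_0H}\psi_Y(dL_0)\big\rangle\,dg_1\cdots dg_p.\tag{6.3}$$
The integral is over $g_i>0$ with $\sum_{i=0}^pg_i=T-L'-\sum_{i=0}^pL_i$. In these terms $L'+\sum L_i\le T_k$, and the number of particles is bounded.

At each order, $e^{\ell H/2}\mathcal Be^{\ell H/2}$ and $e^{\ell H/2}\psi_Y$ have finite total variation. If the points of $Y$ tend to distinct points of $\mathbb B$, the latter variation is $O\big(\prod_{z\in Y}x(z)^a\big)$ for every $a<\Delta$.

*Proof.* *Blocks.* Consider the set formed by $-T$, $0$ and the times in $[-T,0]$. At order at most $k$ it has at most $k+2$ elements, so it has a gap. Remove a length $3\ell$ from both ends of each gap. This leaves *free intervals*, of lengths $g_0,\dots,g_p$.

Call the components of their complement in $\mathbb R$ *blocks*. The first and last blocks are half-lines, and they contain $e^{-T}Y$ and $\iota Y'$ respectively. Let $L_0,\dots,L_p,L'$ be the lengths of the intersections of the blocks with $[-T,0]$. Their sum is at most $T_k$. Each vertex belongs to one block, and its coordinate $\tau$ is at least $2\ell$ away from the ends of that block.

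A vacuum component that meets two blocks is always retained. For a component inside one block, retention depends only on the data of that block. Thus the constraints on graphs and times factor over the blocks.

*Operators.* Suppose an edge joins $z$, in a block with right end $c$, to $w$, in a later block with left end $c'$. By Proposition 3.3(a) and (6.1), it contributes the smooth factor
$$\sum_\alpha f_\alpha(e^{-c}z)\;e^{-E_\alpha(c'-c)}\;f_\alpha\big(\iota(e^{-c'}w)\big).$$
Cut all such edges. In each block, a half-edge is then either paired within the block, or outgoing, or incoming. Attach the first mode function above to the outgoing half-edges and the second to the incoming ones. This gives an amplitude $A(\alpha_1,\dots;\beta_1,\dots)$.

To an intermediate block of length $L$, associate the operator
$$\sum_{\alpha,\beta}A(\alpha_1,\dots;\beta_1,\dots)\;a^*_{\alpha_1}a^*_{\alpha_2}\cdots\,e^{-LH}\,a_{\beta_1}a_{\beta_2}\cdots .$$
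Sum over the graphs of the block with the weights of (2.1), and integrate over their relative times. The image of this measure under $L$ is $\mathcal B(dL)$. The first block has only outgoing half-edges. Applying its creation operators to the vacuum defines $\psi_Y(dL)$, which is independent of $T$ by dilation invariance.

Wick's theorem restores the cut edges with the correct exponential factors. The factorials in (2.1) distribute the labelled vertices among the blocks. Reality and invariance under $\iota$ show that the last block gives the adjoint of $\psi_{Y'}$, and that $\mathcal B$ is self-adjoint. This proves (6.3), once the sums and integrals are shown to converge absolutely.

*Bounds.* Dilate so that an end of the block is at $\tau=0$. By (6.2), a cut half-edge is bounded by $e^{-\ell E_\alpha}$ times the weight of an edge to $o$. We also have $\int[b(\tau-t)]_j\,dt\le C$.

So (3.6) and Lemma 4.1 bound every component that has a cut half-edge or an external vertex. They give a factor $x(z)^a$ for each $z\in Y$. The remaining components are retained vacuum graphs, and they are integrable by the proof of Lemma 6.2. Altogether, the time integral of $|A|$ is $O(e^{-\ell(\sum E_{\alpha_i}+\sum E_{\beta_i})})$.

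Finally, $\sum_\alpha e^{-\ell E_\alpha/2}<\infty$. The operators $a^*\cdots a^*e^{-(L-\ell)H}a\cdots a$ of a given degree are uniformly bounded, since $L\ge6\ell$ and $H$ is at least $\Delta$ times the number operator. The stated bounds follow. ∎

### 6.3. Convergence of the expansion in energies.

Put
$$\widehat\psi_Y(\zeta)=\int e^{\zeta L}\psi_Y(dL),\qquad\mathcal A(\zeta)=H-\zeta-\int e^{\zeta L}\mathcal B(dL).$$
Then $\mathcal A(\bar\zeta)^*=\mathcal A(\zeta)$. The inverse $\mathcal A(\zeta)^{-1}$ is defined by its Neumann series in $\lambda$.

**Proposition 6.4.** For every $T>0$, we have $S(T)=\sum_Ee^{-ET}p_E(T)$, where
$$e^{-ET}p_E(T)=-e^{-e_0T-e_1}\operatorname*{Res}_{\zeta=E}\;e^{-\zeta T}\big\langle\widehat\psi_{Y'}(\bar\zeta),\,\mathcal A(\zeta)^{-1}\widehat\psi_Y(\zeta)\big\rangle .\tag{6.4}$$
At each order, the $p_E$ are polynomials of bounded degree, and only finitely many classes of $E$ modulo $1$ occur. They do not depend on $\ell$. For every $T_*>0$ and $a<\Delta$, their coefficients are
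$$O\Big(e^{ET_*}\prod_{z\in Y\sqcup Y'}x(z)^a\Big),\tag{6.5}$$
uniformly as $Y$ and $Y'$ tend to configurations in $\mathbb B$.

*Proof.* In (6.3), insert the spectral projections of $H$ on the free intervals. With $T'=T-L'-\sum L_i>0$, use the identity
$$\int_{g_i>0,\ \sum g_i=T'}e^{-\sum E_ig_i}\,dg_1\cdots dg_p=-\sum_E\operatorname*{Res}_{\zeta=E}\frac{e^{-\zeta T'}}{\prod_i(E_i-\zeta)} .$$
The number of particles is bounded, so the $E_i$ lie in finitely many classes modulo $1$. Their nonzero differences are therefore bounded below. Each residue is $e^{-ET'}$ times a polynomial in $T'$ with bounded degree and bounded coefficients.

The sums over the $E_i$ converge absolutely, because Proposition 6.3 supplies a factor $e^{-\ell E_i}$ for each. Collect the residues at $E$ and use Lemma 6.2. At order $k$, this proves the expansion for $T>T_k$, and (6.5) with $T_*=T_k$.

An expansion of this form is determined by the asymptotics of $S(T)$ as $T\to\infty$. So the $p_E$ are independent of $\ell$. For fixed $k$, we may now choose $\ell$ so that $T_k$ is as small as we please. ∎

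### 6.4. The state space and the dilation operator.

Fix $\ell$ and $E$. Let $\mathscr O$ be the space of germs at $E$ of holomorphic functions with values in $\mathfrak F$ and with bounded particle number.

Every such germ is uniquely of the form $v+(H-\zeta)h(\zeta)$, where $v\in\mathfrak F_E$ is constant and $h$ takes values in the domain of $H$. Since $\mathcal A=H-\zeta+O(\lambda)$, induction on the order gives
$$\mathscr O[[\lambda]]/\operatorname{Ran}\mathcal A\;\cong\;\mathcal V_E .$$
The form
$$(h,h')=-\operatorname*{Res}_{\zeta=E}\big\langle h(\bar\zeta),\mathcal A(\zeta)^{-1}h'(\zeta)\big\rangle$$
is Hermitian and vanishes on $\operatorname{Ran}\mathcal A$. Modulo $\lambda$, it is the inner product of $\mathfrak F_E$. Its Gram matrix thus has a Hermitian square root $1+O(\lambda)$. Using this, we make the identification with $\mathcal V_E$ unitary.

Multiplication by $\zeta$ acts on the quotient, is self-adjoint, and equals $E$ modulo $\lambda$. In particular $(\zeta-E)^k$ acts as $O(\lambda^k)$. So multiplication by $e^{-\zeta T}$ is the exponential of this operator. Define
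$$\boxed{D=\zeta+e_0,\qquad\Psi^\circ_E(Y)=e^{-e_1/2}\,[\widehat\psi_Y],\qquad\Psi_E(Y)=\prod_{z\in Y}x(z)^{-\Delta_\lambda}\,\Psi_E^\circ(Y).}$$
Then (6.4) equals $\langle\Psi_E^\circ(Y'),e^{-TD}\Psi_E^\circ(Y)\rangle$. This proves (2.2) for interior configurations.

At $\lambda=0$, the vector $\Psi_E^\circ(Y)$ is the projection on $\mathfrak F_E$ of
$$\prod_{z\in Y}\Big(\sum_\alpha f_\alpha(z)a_\alpha^*\Big)\Omega,$$
where $\Omega$ is the vacuum, plus terms of the same kind for smaller configurations. The $f_\alpha$ are linearly independent, so these vectors span $\mathfrak F_E$. Hence finitely many interior configurations $Y_1,\dots,Y_N$ give a basis $\Psi_E^\circ(Y_i)$ of $\mathcal V_E$. Since the $p_E$ are independent of $\ell$, so are the data $(\mathcal V_E,D,\Psi_E)$, up to a unique unitary isomorphism.

It remains to construct $\pi$. Give translations the degree $w=1$, rotations and the dilation the degree $w=0$, and special conformal fields the degree $w=-1$. For a Killing field $\xi$ of degree $w$, invariance of $S$ gives
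$$\big(\xi_Y+q^w(\iota_*\xi)_{Y'}\big)\,S(\iota Y'\cup qY)=0,$$
where $\xi_Y$ differentiates all points of $Y$. The estimates above also hold for derivatives in the external points. We may therefore compare the terms of the expansions, and we find
$$\big\langle\Psi^\circ_E(Y'),\,\xi_Y\Psi^\circ_E(Y)\big\rangle=-\big\langle(\iota_*\xi)_{Y'}\Psi^\circ_{E-w}(Y'),\,\Psi^\circ_{E-w}(Y)\big\rangle .$$
Taking $Y'=Y_i$ shows that
$$\pi(\xi)\Psi^\circ_{E-w}(Y)=\xi_Y\Psi^\circ_E(Y)$$
defines a linear map $\mathcal V_{E-w}\to\mathcal V_E$. The same identity gives $\pi(\xi)^*=-\pi(\iota_*\xi)$. The commutation relations hold on the spanning vectors. The dilation acts as $D$, as one sees by differentiating the expansion in $T$. This proves Theorem 2.2(ii).

### 6.5. Passing to the boundary.

Now let $Y,Y'\subset\mathbb B$ be arbitrary. Move their boundary points to height $\varepsilon$, keeping $|z|$ fixed. Let $\Phi_\varepsilon(T)$ be the left side of (2.2) for the new configurations $Y_\varepsilon,Y'_\varepsilon$, with $q=e^{-T}$. Fix an order in $\lambda$.

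By (6.5), $\Phi_\varepsilon$ is holomorphic in $\operatorname{Re}T>0$. On compact sets it is $O(\varepsilon^{-\eta})$ for every $\eta>0$. By Theorem 2.1, there is $\beta>0$ such that
$$|\Phi_\varepsilon-\Phi_{\varepsilon/2}|\le C\varepsilon^\beta\qquad\text{on }[1,2].$$
The two-constants theorem now bounds $\Phi_\varepsilon-\Phi_{\varepsilon/2}$ on any compact subset of the half-plane by $C\varepsilon^{\theta\beta-\eta}$. Here $\theta>0$ depends only on the compact set. Choose $\eta<\theta\beta$. Then $\Phi_\varepsilon$ converges locally uniformly along $\varepsilon=2^{-i}$.

By Proposition 6.4, there is a finite sum
$$\Phi_\varepsilon(T)=\sum_{\mu,j}T^je^{-\mu T}h^\varepsilon_{\mu,j}(e^{-T}),$$
where the real numbers $\mu$ are distinct modulo $1$ and the $h^\varepsilon_{\mu,j}$ are holomorphic in the unit disc. The values $h^\varepsilon_{\mu,j}(e^{-T})$ are recovered from finitely many values $\Phi_\varepsilon(T+2\pi ip)$, $p\in\mathbb N$, by inverting a confluent Vandermonde matrix. So the $h^\varepsilon_{\mu,j}$ converge uniformly on circles, and hence locally uniformly in the disc.

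The limit of $\Phi_\varepsilon$ therefore has an absolutely convergent expansion, whose terms are the limits of
$$\langle\Psi_E(Y'_\varepsilon),e^{-TD}\Psi_E(Y_\varepsilon)\rangle .$$
Taking $Y'=Y_1,\dots,Y_N$ shows that $\Psi_E(Y_\varepsilon)$ converges. Call its limit $\Psi_E(Y)$. This completes the proof of Theorem 2.2. ∎

### 6.6. Proof of Theorem 2.3.

We repeat the construction on $X$. Only the last block and the rule for vacuum graphs change.

Choose a smooth function $\tau$ on $\overline X\setminus\{0\}$ that equals $\log|z|$ for $|z|\le R_0^{1/2}$ and exceeds $\frac12\log R_0$ elsewhere. Take $8\ell<\log R_0$ and put $\epsilon=\ell/8$.

*Mode expansions.* Let $c\le3\ell$ range over a bounded interval. Let $\chi_c$ be a cutoff in $\tau$, equal to $1$ for $\tau\le c$ and to $0$ for $\tau\ge c+\epsilon$. Invertibility of $P$ on $L^2(\mathbb H)$ gives
$$\chi_cG=G^{\mathbb H}\chi_c+G^{\mathbb H}[P,\chi_c]\,G .$$
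If $\tau(w)\notin[c-\epsilon,c+2\epsilon]$, then (3.3) bounds the kernel of $[P,\chi_c]G$ at $(z',w)$ by $Cx(z')^\Delta x(w)^\Delta$. For such $w$ and for $\tau(z)<c-2\epsilon$, formula (6.1) and Lemma 6.1 give
$$G(z,w)=\chi_c(w)G^{\mathbb H}(z,w)+\sum_\alpha f_\alpha(z)h_\alpha(w),\qquad|\nabla^jh_\alpha|\le Ce^{-E_\alpha(c-\epsilon)}x^\Delta .\tag{6.6}$$
On $\tau<c-\epsilon$ we have $Ph_\alpha=0$. So the same argument applies to $h_\alpha$, with the cutoff $\chi_{c-3\epsilon}$. For $\tau(z),\tau(w)<c-5\epsilon$, we get
$$(G-G^{\mathbb H})(z,w)=\sum_{\alpha,\beta}R_{\alpha\beta}f_\alpha(z)f_\beta(w),\qquad|R_{\alpha\beta}|\le Ce^{-(E_\alpha+E_\beta)(c-4\epsilon)}.\tag{6.7}$$

With $c=3\ell$, formula (6.6) also shows that $G-G^{\mathbb H}$ is smooth for $\tau\le2\ell$. There it is $O(x(z)^\Delta x(w)^\Delta)$ with all derivatives. In this region $Q^s$ is the same on $X$ and on $\mathbb H$. So, by Definition 2.2, amplitudes expand into hyperbolic amplitudes multiplied by factors $(G-G^{\mathbb H})_e$.

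*Vacuum graphs.* Expand in this way each connected vacuum graph whose times are all negative. Retain its purely hyperbolic term by the previous rule. These terms sum to $e_0T$, because the largest time ranges over $[-T,0)$.

Retain all its other terms. They are absolutely integrable by Lemma 4.1, since a factor $G-G^{\mathbb H}$ is bounded like two edges to $o$.

A vacuum graph with some nonnegative time is retained if its times have a gap. Such a graph has a vertex in $\tau\ge-\ell$, and $\tau$ is Lipschitz for $\bar g$ near that set. So the gap forces $r$ to be bounded below on at least one edge. That edge is bounded like two edges to $o$, and Lemma 4.1 again gives absolute integrability.

The last two families do not depend on $T$. Thus $Z(T)=e^{e_0T+e_1'}S(Y'\cup e^{-T}Y)$, with the same $e_0$ as before. Every discarded term lies in a single block.

*Blocks.* Let $c_*$ be the left end of the last block, and take $c=c_*+\ell$. Use (6.6) for edges entering the last block. Use (6.7) for edges with both ends in earlier blocks, and regard each factor $f_\alpha$ as an outgoing half-edge.

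The earlier blocks then give exactly $\psi_Y$ and $\mathcal B$. The last block gives a measure with values in linear forms on $\mathfrak F$. These are built from its amplitudes with legs $e^{c_*E_\alpha}h_\alpha$ and from the factor
$$\exp\Big(\tfrac12\sum e^{c_*(E_\alpha+E_\beta)}R_{\alpha\beta}\,a_\alpha a_\beta\Big).$$
By (6.6), (6.7) and Lemma 4.1, this measure has finite total variation on vectors with bounded particle number. The bound again contains $x(z)^a$ for each $z\in Y'$. The factor $e^{-\ell E_p/2}$ from the preceding block suffices to sum over the last energy.

So Proposition 6.4 holds, with $\langle\widehat\psi_{Y'}(\bar\zeta),\cdot\rangle$ replaced by an entire family of linear forms. The residue in (6.4) then defines a linear form on $\mathscr O[[\lambda]]/\operatorname{Ran}\mathcal A=\mathcal V_E$. After normalization, this is $\Lambda_E(Y')$, and the theorem holds for interior points. The argument of §6.5 extends it to boundary points. The forms $\Lambda_E(Y'_\varepsilon)$ converge because their values on the basis $\Psi_E(Y_i)$ do. ∎

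## 7. Appendix: technical details.

### 7.1. The evaluator.

We use the following properties of $\mathrm{Ev}$, from [GPZ] and [DZ, §6.2 and §7.2]. It is real and invariant under permutations of the variables. It is evaluation on holomorphic germs. It is multiplicative on germs in disjoint sets of variables.

The projection is computed by partial fractions and Taylor division in linear coordinates, and both preserve homogeneity. Hence, for a fixed product $\Pi$ of linear forms in $s-(1,\dots,1)$, the number $\mathrm{Ev}(h/\Pi)$ is a fixed finite linear combination of derivatives of $h$ at $(1,\dots,1)$.

So $\mathrm{Ev}$ extends to vector-valued germs and commutes with continuous linear maps. It preserves estimates on numerators. It is also multiplicative for continuous bilinear pairings of germs in disjoint variables.

### 7.2. Resolution of singularities with parameters.

**Lemma 7.1.** Let $F$ be a connected graph with a root $v_0$, and let $\chi$ have small enough support. Consider a chart in which the metric depends smoothly on a parameter in a compact set. Then
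$$\int\prod_{e\in F}Q_e^{s_e}\;\varphi\prod_{v\ne v_0}dv(z_v)$$
extends to a meromorphic germ with linear poles and with a fixed denominator. Its numerator is smooth in the root and in the parameter. Its derivatives of order $j$ are bounded by the $C^{j+\nu}$ norm of $\varphi$ near the root, where $\nu$ is independent of $N$.

*Proof.* Replace the heat time by $t^2$. Up to the factor $1/\Gamma(s)$, each $Q_e^s$ becomes
$$\int_0^1t^{2s-1-p_e}\,k_e\Big(t,z,\frac{w-z}t\Big)\,dt,$$
where $p_e$ is $n+1$ plus the number of derivatives on $e$. The function $d(z,z+th)^2/t^2$ is smooth, and it is at least $c|h|^2$ on the support of the cutoff. Hence $k_e$ is smooth in all variables, including the parameter, and its derivatives decrease rapidly in $h$.

In the sector $t_1\le\dots\le t_{|F|}$, put $t_e=u_eu_{e+1}\cdots u_{|F|}$. Build a spanning tree by adding the edges in increasing order and skipping those that close a cycle. For a tree edge $e$, write the difference of its ends as $t_eh_e$.

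The ends of a skipped edge $e$ are joined by tree edges $e'<e$. So their difference, divided by $t_e$, is a linear combination of the $h_{e'}$ whose coefficients are signed monomials in $u$. For a self-loop it is zero.

The integrand is therefore $\prod_eu_e^{2(s_1+\dots+s_e)+n_e}$, with integers $n_e$ independent of $N$, times a smooth function that decreases rapidly in the $h_e$. Integrate in the $h_e$. Then integrate by parts in the $u_e$ until the integral converges near $s=(1,\dots,1)$. The number of integrations by parts and the resulting denominator depend only on the $n_e$. ∎

### 7.3. Proof of Proposition 3.3.

For any $j$, the remainder $\Theta$ is $C^j$ once $N$ is large. So Lemma 7.1 shows that Definition 2.2 makes sense.

Changing $\chi$ or $N$ changes $Q^s+\Theta$ by a holomorphic family of $C^\nu$ kernels that vanishes at $s=1$. By §7.1, this does not change $\mathcal R$. On a closed manifold, the kernel of $P^{-s}$ differs from $Q^s+\Theta$ by such a family. So the definition agrees with that of [DZ].

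*(a)* Off the diagonal, $Q^s$ is smooth and holomorphic in $s$. By multiplicativity, the terms with $e\in F$ and $e\notin F$ combine into the factor $Q_e^1+\Theta_e=G_e$. The other assertions follow directly from §7.1.

*(b) and (c).* We first claim that, for $N$ large in terms of $j$,
$$|\nabla^j\Theta|\le C\sigma^\Delta\ \text{ on }X\times X,\qquad|\nabla^j(\Theta-\Theta^{\mathbb H})|\le C\varepsilon\sigma^\Delta\ \text{ on }U_\varepsilon\times U_\varepsilon .\tag{7.1}$$
In the rescaled charts, the squared distance and the heat coefficients depend smoothly on the center. In adapted coordinates, they take their hyperbolic values when the center is $(0,0)$. Away from the diagonal, (7.1) therefore follows from (3.3) and (3.5).

Near the diagonal, Theorem 3.2 gives both bounds in a fixed negative Sobolev norm. By the transport equations and the symmetry of the heat coefficients, $(P_z+P_w)\Theta$ is a locally constructed kernel whose regularity grows with $N$. It is uniformly bounded in the corresponding norms, and it differs from its hyperbolic counterpart by $O(\varepsilon)$. Interior estimates for the elliptic operator $P_z+P_w$ now give (7.1).

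Next choose $\chi$ so small that each connected set of edges in $F$ is confined to a ball of radius less than $\min(c,1)/4$ in one chart. Fix $F$, and consider the components of the graph with vertex set $V(\Gamma)$ and edge set $F$. If a component contains two pinned vertices, the term vanishes. Otherwise, root each component at its pinned vertex, or arbitrarily if it has none.

For fixed roots, apply Lemma 7.1 to each component, with the test function $\varphi\prod_{e\notin F}\Theta_e$. By (7.1) and slow variation, the result and its derivatives are bounded by the integral of $[\varphi]_{j+\nu}\prod_e\sigma_e^\Delta$ over small balls around the roots. Integrating over the unpinned roots gives (3.6).

For (c), replace the factors by their hyperbolic counterparts one at a time. Each replacement gains a factor $\varepsilon$. For the factors $\Theta_e$, this is (7.1). For the other factors, it follows from smooth dependence on the center of the chart.

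*(d)* For large $\operatorname{Re}s_e$, the regularized identity is Fubini's theorem. By Lemma 7.1, the factor coming from $\Gamma_2$ continues to a germ with values in $C^\nu$ functions of $z_w$. The two factors depend on disjoint sets of variables, so §7.1 applies. For a single edge, $Q^s$ is holomorphic near $s=1$ as a distribution, and $Q^1+\Theta=G$. ∎
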